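\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assum}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Hu}{\mathcal H}
\newcommand{\En}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\nor}[1]{\Vert #1\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Critical NLS outside several convex obstacles]{On scattering for critical nonlinear Schr\"odinger equations outside several convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite energy solution of the defocusing quintic Schr\"odinger equation outside two disjoint balls of $\R^3$, with Dirichlet boundary condition, is global and scatters. The same holds for the focusing equation below the ground state. To our knowledge, this is the first large data scattering theorem for a Schr\"odinger equation outside a trapping obstacle.

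The result covers any finite family of strictly convex obstacles which satisfies Ikawa's conditions and a symmetry condition with respect to a line or a plane, so the trapped set may be fractal. Global well-posedness is obtained without the symmetry condition.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the energy-critical nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}\tag{NLS$_\Omega$}
\begin{cases}
i\partial_tu+\Delta u=\iota|u|^4u &\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,\\
u(0)=u_0\in\dot H^1_0(\Omega),
\end{cases}
\end{equation}
in $\Omega=\R^3\setminus(\Theta_1\cup\dots\cup\Theta_N)$. The obstacles $\Theta_j$ are disjoint compact sets with smooth boundary. They are strictly convex, meaning that their principal curvatures are positive. The equation is defocusing for $\iota=1$ and focusing for $\iota=-1$, and it conserves
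\[
\En(u)=\frac12\int|\nabla u|^2+\frac\iota6\int|u|^6 .
\]
A global solution \emph{scatters} if there are $u_\pm\in\dot H^1_0(\Omega)$ with $\nor{u(t)-e^{it\Delta_\Omega}u_\pm}_{\dot H^1}\to0$ as $t\to\pm\infty$. Let $W=(1+|x|^2/3)^{-1/2}$ be the Euclidean ground state. If $\iota=1$, we set $E^*=+\infty$ and call every datum \emph{admissible}. If $\iota=-1$, we set $E^*=\En(W)$ and call $u_0$ admissible when
\[
\En(u_0)<\En(W),\qquad\nor{\nabla u_0}_2<\nor{\nabla W}_2 .
\]

In $\R^3$, admissible solutions are known to scatter. In the defocusing case this is due to Bourgain \cite{Bo} for radial data, and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in general. In the focusing case it is due to Kenig and Merle \cite{KM} for radial data. The non-radial case was settled very recently by Su and Zhao \cite{SZ}; see also Chung and Han \cite{CH}.

The Cauchy problem outside non-trapping obstacles was studied in \cite{BGT,Iv,IvP,BSS}. Large data scattering for subcritical powers was obtained outside star-shaped obstacles, starting with Planchon and Vega \cite{PV}. For the critical power, Li, Smith and Zhang \cite{LSZ} treated radial defocusing solutions outside a ball. Killip, Vi\c san and Zhang \cite{KVZ} then treated all defocusing solutions outside \emph{one} strictly convex obstacle.

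When $N\ge2$, the shortest segment joining two obstacles is a periodic ray, and two tools of these works disappear. No Morawetz weight can be strictly convex along such a ray, and the local smoothing estimate is false \cite{Bu04}. Lafontaine \cite{La1,La2} showed that Strichartz estimates nevertheless hold without loss, which gives scattering for small data. For large data, he proved scattering in a model where two obstacles are replaced by two repulsive potentials \cite{La3}. The problem with obstacles has remained open, as far as we know, even for two balls.

For the \emph{wave} equation, Lafontaine and Laurent \cite{LL} recently proved large data scattering outside two strictly convex obstacles, provided the line carrying the periodic ray meets their boundaries normally. We adapt their main idea to \eqref{NLS}, under the following hypotheses.

\begin{assum}[Symmetry]\label{A:sym}
There is a line or a plane $\Sigma$ such that the orthogonal projection onto $\Sigma$ maps each $\Theta_j$ into itself.
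\end{assum}

\begin{assum}[Ikawa's conditions]\label{A:ik}
Either $N\le2$, or the following holds. The convex hull of any two obstacles meets no third one, and $\kappa d>N$, where $\kappa$ is the smallest principal curvature of the obstacles and $d$ is the smallest distance between two of them.
\end{assum}

\begin{thm}\label{T:main}
Under Assumptions \ref{A:sym} and \ref{A:ik}, and for both signs $\iota=\pm1$, every admissible solution of \eqref{NLS} is global and scatters. Moreover, for each $E<E^*$ there is $C(E)$ such that admissible solutions of energy at most $E$ satisfy
\[
\nor{u}_{L^5(\R,L^{30}(\Omega))}+\nor{u}_{L^{10}(\R\times\Omega)}\le C(E).
\]
\end{thm}

Here are some examples. For $N=2$ and $\Sigma$ a line, Assumption \ref{A:sym} is the hypothesis of \cite{LL}, and it holds for any two balls. It also holds for any number of obstacles sharing a plane of symmetry. Thus Theorem \ref{T:main} applies to $N$ small enough balls centered at coplanar points, no three of which are collinear. For $N\ge3$ the trapped rays then form a Cantor set. Finally, a single obstacle always satisfies Assumption \ref{A:sym}, with $\Sigma$ the line carrying a diameter. We then recover \cite{KVZ}, and the focusing statement appears to be new even in this case.

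Our second result requires no symmetry. In particular it applies outside two arbitrary strictly convex obstacles.

\begin{thm}\label{T:gwp}
Under Assumption \ref{A:ik} alone, every admissible solution of \eqref{NLS} is global. If its energy is at most $E<E^*$, then $\nor u_{L^5(I,L^{30})}\le C(E)(1+|I|)^{1/5}$ for every interval $I$.
\end{thm}

We do not prove scattering without Assumption \ref{A:sym}, and we leave this question open.

The proof follows the concentration-compactness/rigidity method of \cite{KM}, as do \cite{KVZ,LL}. The idea we take from \cite{LL} is that a multiplier may degenerate on the trapped set, as long as it is only applied to objects that can neither concentrate there nor escape to infinity. Suppose $0\in\Sigma$ and let $M$ be the orthogonal projection onto $\Sigma^\perp$. Our multiplier is the vector field $Mx$, which vanishes on $\Sigma$ and points out of the obstacles. When $\Sigma$ is a line, it is the rescaled limit of the gradient of the weight $|x-c|+|x+c|$ of \cite{La3,LL} as $c\to\infty$. When $\Sigma$ is a plane, it is a classical Rellich field, used for instance in \cite{CSGS}.

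We use this field twice. It rules out solutions with a compact flow (Theorem \ref{T:rig}). It also shows that the local energy of a sequence of linear solutions can lose compactness only on the null set $\Sigma$, and the Strichartz estimates forbid that (Proposition \ref{P:loc}). This replaces local smoothing.

The other main step is to show that a concentrated linear wave never concentrates again (Proposition \ref{P:disp}). For one obstacle, \cite{KVZ} proves this with a wave packet parametrix. We instead write the Schr\"odinger flow as a superposition of wave flows, and use the description of concentrating waves in \cite{GG,LL}. Components of different speeds reach a given point at different times, which prevents refocusing. A related mechanism was used by Jao \cite{Jao} for non-trapping metrics.

\subsection*{Structure of the paper}
Section \ref{S:pre} collects the perturbative theory, the Morawetz inequality and the vocabulary of profiles. Sections \ref{S:free} and \ref{S:conc} prove that linear profiles disperse. Section \ref{S:lin} gives the linear profile decomposition, and Section \ref{S:cc} constructs a solution with a compact flow. Section \ref{S:rig} rules it out and concludes the proofs. Section \ref{S:geo} contains two facts about rays, and the appendix treats the Riesz transform.

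\section{Preliminaries}\label{S:pre}

Assumption \ref{A:ik} is in force throughout. Assumption \ref{A:sym} is used only where we say so.

\subsection{Notations}
A \emph{model domain} $D$ is $\R^3$, a half-space, or the image of $\Omega$ under a translation and a dilation. Functions on $D$ are extended by zero, and $\nu$ is the unit normal pointing into $D$. We write $\Hu(D)=\dot H^1_0(D)\subset\dot H^1(\R^3)$. The Dirichlet flow $e^{it\Delta_D}$ is unitary on $\Hu(D)$. We set $H=-\Delta_\Omega$, $F(u)=|u|^4u$, $\R^3_+=\{x_3>0\}$, and
\[
\nor u_{S(I)}=\nor u_{L^5(I,L^{30})},\quad
\nor u_{X(I)}=\nor{\nabla u}_{L^5(I,L^{30/11})},\quad
\nor f_{Y(I)}=\nor{\nabla f}_{L^1(I,L^2)}.
\]
The interval is omitted when $I=\R$. We fix a smooth cutoff $0\le\zeta\le1$, on $\R^3$ or on $\R$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

Under Assumption \ref{A:sym} we take $0\in\Sigma$ and define $M$ as above. If $x\in\partial\Theta_j$, then $x-Mx\in\Theta_j$. Strict convexity therefore gives
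\begin{equation}\label{out}
Mx\cdot\nu(x)>0\qquad\text{for all }x\in\partial\Omega\setminus\Sigma .
\end{equation}

\subsection{Perturbative theory}
We rely on the following two results.

\begin{thm}[\cite{Iv} for $N=1$, \cite{La1} for $N=2$, \cite{La2} for $N\ge3$]\label{T:str}
If $\frac2q+\frac3r=\frac32$ and $q>2$, then $\nor{e^{it\Delta_\Omega}f}_{L^q(\R,L^r)}\lesssim\nor f_2$.
\end{thm}

The hyperbolicity hypothesis of \cite{La2} is Ikawa's summability condition over periodic rays \cite{Ik}. The inequality $\kappa d>N$ is the usual sufficient condition for it, see \cite{Bu04}.

\begin{thm}[\cite{CKSTT} for $\iota=1$, \cite{SZ} for $\iota=-1$]\label{T:euc}
Every admissible datum in $\dot H^1(\R^3)$ gives a global solution of the equation in $\R^3$, which scatters.
\end{thm}

Theorem \ref{T:str} and Lemma \ref{L:riesz} give
\[
\nor{\nabla e^{it\Delta_D}f}_{L^{9/2}L^{54/19}}\lesssim\nor{\nabla f}_2
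\]
for $D=\Omega$. By scaling and odd reflection, this holds in all model domains with one constant. The H\"older and Sobolev inequalities give
\begin{equation}\label{interp}
\nor z_S\lesssim\nor z_X\lesssim\nor{\nabla z}_{L^\infty L^2}^{1/10}\nor{\nabla z}_{L^{9/2}L^{54/19}}^{9/10},\qquad
\nor z_S\lesssim\nor z_{L^\infty L^6}^{1/10}\nor{\nabla z}_{L^{9/2}L^{54/19}}^{9/10}.
\end{equation}
By Minkowski's inequality, Dirichlet solutions of $i\partial_tz+\Delta z=f$ satisfy
\begin{equation}\label{duh}
\nor z_{X(I)}+\nor{\nabla z}_{L^\infty(I,L^2)}\lesssim\nor{\nabla z(t_0)}_2+\nor f_{Y(I)},\qquad t_0\in I .
\end{equation}
Finally, $\nor{F(u)}_Y\lesssim\nor u_S^4\nor u_X$ and
\begin{equation}\label{lip}
\nor{F(u)-F(v)}_Y\lesssim(\nor u_S+\nor v_S)^3(\nor u_X+\nor v_X)\nor{u-v}_X .
\end{equation}
The usual contraction and subdivision arguments, as in \cite[Section 2]{KM}, then give the following.

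\begin{prop}\label{P:cauchy}
Let $D$ be a model domain.
\begin{enumerate}
\item Each $u_0\in\Hu(D)$ gives a unique maximal solution, continuous in $\Hu(D)$ and locally in $X$. Its energy is conserved. Its lifespan is bounded below when $u_0$ stays in a compact set. It is global and scatters if and only if its $S$ norm is finite, and its $X$ norm is then finite too.
\item If $\nor{\nabla u_0}_2\le A$, $0\in I$ and $\nor{e^{it\Delta_D}u_0}_{S(I)}\le\delta(A)$, then $u$ exists on $I$ and $\nor u_{X(I)}\lesssim\nor{\nabla u_0}_2$.
\item For $\phi\in\Hu(D)$ and $\sigma\in\{0,\pm\infty\}$, the equation
\begin{equation}\label{prof}
U(t)=e^{it\Delta_D}\phi-i\iota\int_\sigma^te^{i(t-s)\Delta_D}F(U(s))\,ds
\end{equation}
has a solution with finite $X$ norm in a neighborhood of $\sigma$.
\item Let $\nor{\tilde u}_{X(I)}\le A$, $0\in I$ and $\tilde u(0)\in\Hu(D)$. Suppose that $\tilde u$ solves the equation up to an error of size at most $\e(A)$ in $Y(I)$, and that $\nor{u_0-\tilde u(0)}_{\dot H^1}\le\e(A)$. Then $u$ exists on $I$ and $\nor u_{X(I)}\le A+1$.
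\end{enumerate}
\end{prop}

Let $\Gamma=\nor{\nabla W}_2^2=3\En(W)$, where $\En$ is the focusing energy. The sharp Sobolev inequality reads $\nor f_6^6\le\Gamma^{-2}\nor{\nabla f}_2^6$. Consequently
\begin{equation}\label{coer}
\nor{\nabla f}_2^2\le3\En(f)\qquad\text{if }\iota=1,\text{ or if }\iota=-1\text{ and }\nor{\nabla f}_2^2\le\Gamma .
\end{equation}
In particular, admissibility is preserved by the flow.

\subsection{The Morawetz inequality}

\begin{lem}\label{L:mor}
Let $u$ be a solution in a model domain $D$, where we also allow $\iota=0$. Let $Z\in C_c^\infty(\R^3,\R^3)$ satisfy $Z\cdot\nu\ge0$ on $\partial D$. Then
\[
\Big[2\operatorname{Im}\int\bar u\,Z\cdot\nabla u\Big]_{t_1}^{t_2}\ge\int_{t_1}^{t_2}\!\!\int\Big(4\operatorname{Re}\sum_{j,k}\partial_jZ_k\,\partial_j\bar u\,\partial_ku-|u|^2\Delta\dv Z+\frac{4\iota}3|u|^6\dv Z\Big).
\]
\end{lem}

\begin{proof}
Consider first $i\partial_tu+\Delta u=f$ with test functions as datum and source. Integration by parts gives an equality, in which the last term is replaced by $2\operatorname{Re}Z\cdot(\bar f\nabla u-\bar u\nabla f)$ and the term $2\iint_{\partial D}|\partial_\nu u|^2Z\cdot\nu\ge0$ is added. We drop the latter. The resulting inequality extends by density to data in $\Hu(D)$ and sources in $L^1\Hu(D)$. Now take $f=\iota F(u)$.
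\end{proof}

The next lemma gives the sign of the right-hand side for $Z=Mx$, also in the focusing case. Virial functionals in a subset of the variables are classical, see for instance \cite{Ma}, and we claim no novelty for it.

\begin{lem}\label{L:var}
For each $E<E^*$ there is $c>0$ such that, for every admissible $f$ with $\En(f)\le E$ and every orthogonal projection $M\ne0$,
\[
4\nor{M\nabla f}_2^2+\frac{4\iota}3(\tr M)\nor f_6^6\ge c\nor f_6^6 .
\]
\end{lem}

\begin{proof}
Only $\iota=-1$ needs an argument. Write $E=(1-\delta)\En(W)$. In any orthonormal coordinates, let $k_i=3\nor{\partial_if}_2^2/\Gamma$, $p=\nor f_6^6/\Gamma$ and $s=(k_1+k_2)/2$. Apply the sharp Sobolev inequality to $f(b_1x_1,b_2x_2,b_3x_3)$ and optimize over $b_1b_2b_3=1$. This gives $p\le k_1k_2k_3\le s^2k_3$. The hypotheses then imply
\[
2s+k_3(1-s^2)\le2(1-\delta),\qquad 2s+k_3<3 .
\]
If $s\ge1$, the left-hand side of the first inequality is at least
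\[
2s+(3-2s)(1-s^2)=2+(s-1)^2(2s+1)\ge2,
\]
which is impossible. So $s<1$, and the first inequality gives $s\le1-\delta$. Thus $\frac13\nor f_6^6\le(1-\delta)^2\nor{\partial_3f}_2^2$. The direction $x_3$ is arbitrary, and we sum over a basis of the range of $M$.
\end{proof}

\subsection{Scale cores and profiles}\label{S:cores}
Let $D$ be $\Omega$ or $\R^3_+$. Following the terminology of \cite{LL}, a \emph{core} is a sequence $\OO=(h_n,t_n,x_n)$ in $(0,\infty)\times\R\times\R^3$. We set
\[
D_n=\frac{D-x_n}{h_n},\qquad G_nz(t,x)=h_n^{-1/2}z\Big(\frac{t-t_n}{h_n^2},\frac{x-x_n}{h_n}\Big).
\]
The map $G_n$ sends solutions in $D_n$ to solutions in $D$, and preserves the $S$ and $X$ norms. We write $\Delta_n=\Delta_{D_n}$, and $P_n$ for the orthogonal projection of $\dot H^1(\R^3)$ onto $\Hu(D_n)$. Two cores are \emph{orthogonal} if
\[
|\log(h_n/h_n')|+h_n^{-2}|t_n-t_n'|+h_n^{-1}|x_n-x_n'|\to\infty .
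\]
In that case $(G_n')^{-1}G_nV\rightharpoonup0$ in $S$ for every $V\in S$.

We discard the cores for which $D_n$ leaves every compact set, since they carry no profile. After extraction, any other core is of one of three types.
\begin{itemize}
\item \emph{Compact.} Either $D=\Omega$ and $(h_n,x_n)$ converges in $(0,\infty)\times\R^3$, or $D=\R^3_+$ and $x_{n,3}/h_n$ is bounded. Changing to a non-orthogonal core, we assume $(h_n,x_n)=(1,0)$ in the first case and $x_{n,3}=0$ in the second. Then $D_n=D=:D_\infty$.
\item \emph{Free.} Either $D=\Omega$ and $h_n+|x_n|\to\infty$, or $D=\R^3_+$ and $x_{n,3}/h_n\to+\infty$. The complement of $D_n$ leaves every compact set or shrinks to a point $a$. We set $D_\infty=\R^3$.
\item \emph{Concentrating.} Here $D=\Omega$, $h_n\to0$, $x_n\to x_0\in\overline\Omega$, and $D_n$ converges locally to a domain $D_\infty$, which is $\R^3$ or a half-space.
\end{itemize}
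Let $\mathcal D=C_c^\infty(D_\infty)$, except in the shrinking case, where $\mathcal D=C_c^\infty(\R^3\setminus\{a\})$. Points have zero capacity, so $\mathcal D$ is dense in $\Hu(D_\infty)$ and in $H^1_0(D_\infty)$. Each element of $\mathcal D$ lies in $C_c^\infty(D_n)$ for large $n$. Hence $P_nf\to f$ for all $f\in\Hu(D_\infty)$. Weak limits of elements of $\Hu(D_n)$ belong to $\Hu(D_\infty)$. We write $\Delta_\infty=\Delta_{D_\infty}$.

\begin{lem}\label{L:conv}
If $f_n\in\Hu(D_n)$ and $f_n\rightharpoonup f$ in $\dot H^1$, then $e^{it\Delta_n}f_n\to e^{it\Delta_\infty}f$ in $L^2_{\rm loc}$, locally uniformly in $t$. If $f_n\to f$ strongly, the convergence holds in $\dot H^1$, locally uniformly in $t$.
\end{lem}

\begin{proof}
Let $z_n=e^{it\Delta_n}f_n$. The spectral theorem gives $\nor{z_n(t)-z_n(s)}_2\lesssim|t-s|^{1/2}$. By the theorems of Rellich and Ascoli, a subsequence converges in $C_{\rm loc}(\R,L^2_{\rm loc})$ to some $z$, bounded in $\Hu(D_\infty)$, with $\nor{z(t)-f}_2\lesssim|t|^{1/2}$. Testing against $\mathcal D$ shows that $z-e^{it\Delta_\infty}f$ is an $H^1_0(D_\infty)$ solution with zero datum. So it vanishes. If $f_n\to f$ and $s_n\to s$, then $z_n(s_n)\rightharpoonup z(s)$ with convergence of the norms.
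\end{proof}

The next two sections are devoted to the following statement.

\begin{prop}[Non concentration]\label{P:disp}
For every core, every $f\in\Hu(D_\infty)$ and every sequence $|\tau_n|\to\infty$, we have $\nor{e^{i\tau_n\Delta_n}P_nf}_6\to0$.
\end{prop}

The flow of $D_\infty$ has the same property, by the compact case or by the Euclidean dispersive estimate. Together with Lemma \ref{L:conv} and \eqref{interp}, this gives
\begin{equation}\label{Sconv}
e^{it\Delta_n}P_nf\to e^{it\Delta_\infty}f\quad\text{in }S(\R),\text{ and in }X(I)\text{ for every bounded }I .
\end{equation}

To prove Proposition \ref{P:disp} we may pass to subsequences, and assume $\tau_n\to+\infty$ and $f=\psi\in\mathcal D$. Then $z_n(t)=e^{it\Delta_n}\psi$ is bounded in $H^1$. It is also bounded in $L^\infty$, because $(1-\Delta_n)z_n$ is bounded in $L^2$ and the kernel of $(1-\Delta_n)^{-1}$ is dominated by the free one. In view of the inequality
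\[
\nor z_{10/3}^{10/3}\lesssim\nor z_{H^1}^2\sup_y\nor z_{L^2(B(y,1))}^{4/3},
\]
it is enough to show that
\begin{equation}\label{goal}
\sup_{y\in\R^3}\nor{z_n(\tau_n)}_{L^2(B(y,1))}\to0 .
\end{equation}

\section{Compact and free profiles}\label{S:free}

If $D=\R^3_+$, the reflection formula gives $\nor{z_n(t)}_\infty\lesssim|t|^{-3/2}$, and \eqref{goal} follows. So let $D=\Omega$.

For a compact core, $t\mapsto e^{it\Delta_\Omega}\psi$ is Lipschitz with values in $H^1\subset L^{54/19}$. It belongs to $L^{9/2}(\R,L^{54/19})$ by Theorem \ref{T:str}. Hence it tends to zero in $L^{54/19}$, which gives \eqref{goal}.

For a free core, let $\Phi$ be the capacitary potential of the obstacles. It equals $1$ on them, is harmonic in $\Omega$, and tends to $0$ at infinity. It satisfies $0\le\Phi\le1$ and $|\nabla\Phi|\lesssim\langle x\rangle^{-2}$. Let $\Phi_n(x)=\Phi(x_n+h_nx)$, and let $v=e^{it\Delta}\psi$ be the Euclidean solution. Then $(1-\Phi_n)v$ vanishes on $\partial D_n$ and
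\[
(i\partial_t+\Delta)\big((1-\Phi_n)v\big)=-2\nabla\Phi_n\cdot\nabla v\quad\text{in }D_n .
\]
We claim that the right-hand side tends to zero in $L^1(\R,L^2)$. We have
\[
\nor{\nabla\Phi_n}_2\lesssim h_n^{-1/2},\qquad|\nabla v(t,x)|\lesssim\langle t\rangle^{-3/2}\big\langle x/\langle t\rangle\big\rangle^{-2}.
\]
This proves the claim if $h_n\to\infty$. Otherwise we may assume that $h_n$ is bounded and $|x_n|\to\infty$. Let $\Lambda=|x_n|/h_n$. The times $|t|\ge\Lambda$ contribute $O(h_n^{-1/2}\Lambda^{-1/2})$. For $|t|\le\Lambda$, we use $|\nabla\Phi_n|\lesssim h_n|x_n|^{-2}$ where $|x|\le\Lambda/2$, and $|\nabla v|\lesssim\langle t\rangle^{1/2}\Lambda^{-2}$ elsewhere. The total is
\[
O\big(\Lambda h_n|x_n|^{-2}+h_n^{-1/2}\Lambda^{-1/2}\big)=O(|x_n|^{-1/2}),
\]
and the claim follows.

Since $\Phi_n\to0$ on $\supp\psi$, the Duhamel formula gives $\sup_t\nor{z_n-(1-\Phi_n)v}_2\to0$. As $\nor{v(\tau_n)}_\infty\to0$, we obtain \eqref{goal}.

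\section{Concentrating profiles}\label{S:conc}

Now $h_n\to0$ and $x_n\to x_0\in\overline\Omega$. We set $s_n=h_n\tau_n$. Up to a constant, this is the distance travelled in the original variables. We distinguish three cases according to the limit of $s_n$.

\subsection{Short times: $s_n\to0$}
Choose a unit vector $e$ and a field $V\in C_c^\infty(\R^3,\R^3)$, tangent to $\partial\Omega$, with $V(x_0)=e$. Let $V_n(x)=V(x_n+h_nx)$. Then
\[
|V_n-e|\lesssim|x_n-x_0|+h_n|x|,\qquad|\nabla V_n|+|\nabla^2V_n|\lesssim h_n .
\]
Both $z_n$ and $\Delta z_n$ are solutions with data in $\mathcal D$, so $\nor{xz_n(t)}_2+\nor{x\Delta z_n(t)}_2\lesssim1+t$ for $t\ge0$. Integration by parts gives $\nor{|x|\nabla z_n(t)}_2\lesssim1+t$. Elliptic regularity in $\Omega$ gives, after rescaling, $\nor{\nabla^2z_n}_2\lesssim\nor{\Delta z_n}_2+h_n^2\nor{z_n}_2\lesssim1$.

The function $J_n=(e\cdot x)z_n+2it\,V_n\cdot\nabla z_n$ vanishes on $\partial D_n$ and solves
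\[
(i\partial_t+\Delta)J_n=2(e-V_n)\cdot\nabla z_n+2it\,[\Delta,V_n\cdot\nabla]z_n .
\]
For $0\le t\le\tau_n$, both terms on the right are $O(|x_n-x_0|+h_n+s_n)=o(1)$ in $L^2$. Hence $\nor{J_n(\tau_n)}_2=o(\tau_n)$. Replacing $V_n$ by $e$ in $J_n(\tau_n)$ costs another $o(\tau_n)$. Therefore $w_n=e^{-i(e\cdot x)^2/4\tau_n}z_n(\tau_n)$ satisfies $\nor{e\cdot\nabla w_n}_2\to0$, and
\[
\sup_{b\in\R}\int_{e\cdot x=b}|z_n(\tau_n)|^2\le2\nor{w_n}_2\nor{e\cdot\nabla w_n}_2\to0 .
\]
This proves \eqref{goal}.

\subsection{From waves to the Schr\"odinger flow}
In the two remaining cases we work in the original variables. Let
\[
\psi_n=h_n^{-1/2}\psi\Big(\frac{\cdot-x_n}{h_n}\Big),\qquad v_n(\tau)=\cos(\tau\sqrt H)\psi_n .
\]
Note that $\nor{v_n(\tau)}_2\lesssim h_n$. We must estimate $e^{ih_ns_n\Delta_\Omega}\psi_n$. For a wave $w$, we write $\vec w=(w,\partial_\tau w)$ and measure it in $\dot H^1\times L^2$. Let $\gamma_\tau(x,\omega)$ be the unit speed ray issued from $x$ in the direction $\omega$. It is reflected at transversal contacts with $\partial\Omega$ and goes straight on at tangential ones.

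\begin{thm}[{\cite[Proposition 4.5 and Lemma 4.6]{LL}}]\label{T:wave}
After extraction, there is a nonnegative $g\in L^1(\mathbb S^2)$ such that for all $\chi\in C_c(\R^3)$, locally uniformly in $\tau$,
\[
\int\chi\,|\nabla_{\tau,x}v_n(\tau)|^2\,dx\longrightarrow\int_{\mathbb S^2}\chi(\gamma_\tau(x_0,\omega))\,g(\omega)\,d\omega .
\]
\end{thm}

This combines the computation of the initial semiclassical measure by Gallagher and G\'erard \cite{GG} with the propagation theorem for such measures \cite{Bu97}.

We transfer it by a transmutation formula, a device that goes back to Kannai \cite{Ka}. For $\beta\in C_c^\infty((0,\infty))$ with $0\le\beta\le1$, let
\[
K_n(\tau)=\frac1{2\pi h_n}\int e^{i(\tau k-s_nk^2)/h_n}\beta(k)\,dk,\qquad T_nw=\int_\R K_n(\tau)w(\tau)\,d\tau .
\]
If $w$ is a finite energy Dirichlet wave in $\Omega$, Fourier inversion gives
\begin{equation}\label{trans}
T_nw=\tfrac12e^{ih_ns_n\Delta_\Omega}\beta(h_n\sqrt H)\big(w(0)+iH^{-1/2}\partial_\tau w(0)\big).
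\end{equation}
In particular $\nor{T_nw}_6\lesssim\nor{\vec w}$, with an absolute constant. The same formula holds for free waves, with the Euclidean Laplacian. For fixed $\rho>0$, two integrations by parts in $k$ give
\begin{equation}\label{tail}
\int_{\dist(\tau,\,2s_n\supp\beta)\ge\rho s_n}|K_n(\tau)|\,d\tau\lesssim_{\beta,\rho}\frac{h_n}{s_n}=\frac1{\tau_n}\to0 .
\end{equation}

By Lemma \ref{L:conv} and L\'evy's continuity theorem, the spectral measure of $\psi$ for $\sqrt{-\Delta_n}$ in $\Hu(D_n)$ converges weakly to its spectral measure for $\sqrt{-\Delta_\infty}$. The latter is absolutely continuous. So, given $\e>0$ and a locally finite set $\mathcal N\subset[0,\infty)$, we can choose $\beta$ with $\supp\beta\cap\mathcal N=\emptyset$ and
\[
\limsup_n\nor{(1-\beta(h_n\sqrt H))\psi_n}_{\dot H^1}\le\e .
\]
By \eqref{trans}, we then have
\begin{equation}\label{approx}
\limsup_n\nor{e^{ih_ns_n\Delta_\Omega}\psi_n-2T_nv_n}_6\lesssim\e .
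\end{equation}

\subsection{Semiclassical times: $s_n\to s\in(0,\infty)$}
By \eqref{approx}, it suffices to show that, for any sequence $(y_n)$ and any $\e$, we can choose $\beta$ as above so that $T_nv_n\to0$ in $L^6(B(y_n,h_n))$ along a subsequence.

If $|y_n|\to\infty$, then for large $n$, $v_n(\tau)$ vanishes on $B(y_n,1)$ when $|\tau|\le|y_n|/2$. We conclude by \eqref{tail}.

Assume now that $y_n\to y_0$. Let $\mathcal L$ be the set given by Lemma \ref{L:len} for $(x_0,y_0)$, and choose $\beta$ with $\mathcal N=\mathcal L/2s$. There is $\rho>0$ such that $|\gamma_\tau(x_0,\omega)-y_0|\ge4\rho$ for all $\omega$ and all $\tau\in2s\supp\beta$. Splitting $\beta$ into finitely many pieces, we may assume that $2s\supp\beta\subset[\tau_*-\rho/2,\tau_*+\rho/2]$ for some such time $\tau_*$. By Theorem \ref{T:wave}, the energy of $v_n(\tau_*)$ in $B(y_0,3\rho)$ tends to zero.

Take $\chi\in C_c^\infty(B(y_0,3\rho))$ equal to $1$ on $B(y_0,2\rho)$. Let $w_n$ be the Dirichlet wave with $\vec w_n(\tau_*)=(1-\chi)\vec v_n(\tau_*)$. Then $\nor{\vec v_n-\vec w_n}\to0$, so $T_n(v_n-w_n)\to0$ in $L^6$. By finite speed of propagation, $w_n(\tau)$ vanishes on $B(y_0,\rho)$ for $|\tau-\tau_*|\le\rho$. So \eqref{tail} gives $T_nw_n\to0$ in $L^6(B(y_0,\rho))$, as required.

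\subsection{Long times: $s_n\to\infty$}
Fix $\e$, and choose $\beta$ satisfying \eqref{approx}. Let $B(0,R/2)$ contain $x_0$ and the obstacles, and let $\chi=\zeta(\cdot/R)$. Almost every ray from $x_0$ escapes, by Lemma \ref{L:esc}. By Theorem \ref{T:wave} and dominated convergence, there is thus $T>0$ such that, with $T_1=T+3R$,
\begin{equation}\label{small}
\limsup_n\sup_{T\le\tau\le T_1}\int_{|x|\le2R}|\nabla_{\tau,x}v_n(\tau)|^2\le\e^2 .
\end{equation}
The function $(1-\chi)v_n$ solves the wave equation in $\R^3$ with zero data at $\tau=0$ and source $[\Delta,\chi]v_n$. Let $b_n$ be the free wave with $\vec b_n(T)=(1-\chi)\vec v_n(T)$. It is generated by the part of this source lying in $[0,T]\times\overline{B(0,2R)}$. Hence $\vec b_n(0)$ is supported in a fixed ball and, by the Huygens principle, $b_n$ vanishes on $B(0,R)$ for $\tau\ge T_1$. The energy estimate on $[T,T_1]$ and \eqref{small} give
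\[
\limsup_n\nor{\vec v_n(T_1)-\vec b_n(T_1)}\lesssim_R\e .
\]
Let $w_n$ be the Dirichlet wave with $\vec w_n(T_1)=\vec b_n(T_1)$. Then $w_n=b_n$ for $\tau\ge T_1$. We write
\[
T_nv_n=T_n(v_n-w_n)+T_n(w_n-b_n)+T_nb_n .
\]
In $L^6$, the first term is $O_R(\e)+o(1)$ by \eqref{trans}, and the second tends to zero by \eqref{tail}. The third equals $e^{ih_ns_n\Delta}q_n$, where $\Delta$ is the Euclidean Laplacian and
\[
q_n=\tfrac12\beta(h_n|\nabla|)\big(b_n(0)+i|\nabla|^{-1}\partial_\tau b_n(0)\big).
\]
The data $\nabla_{\tau,x}b_n(0)$ are bounded in $L^1\cap L^2$, so $\nor{q_n}_1+\nor{q_n}_2\lesssim h_n$. The Euclidean dispersive estimate gives
\[
\nor{T_nb_n}_6\lesssim\big(h_n(h_ns_n)^{-3/2}\big)^{2/3}h_n^{1/3}=s_n^{-1}\to0 .
\]
Since $R$ does not depend on $\e$, we get $\nor{e^{ih_ns_n\Delta_\Omega}\psi_n}_6\to0$. The proof of Proposition \ref{P:disp} is complete.

\section{Linear profile decomposition}\label{S:lin}

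Let $(z_n)$ be linear solutions in $D$, bounded in $\Hu(D)$. We say that $(z_n)$ \emph{vanishes along} a core $\OO$ if $G_n^{-1}z_n\rightharpoonup0$ in $S$. By Lemma \ref{L:conv}, this is equivalent to $(G_n^{-1}z_n)(0)\rightharpoonup0$ in $\dot H^1$. The \emph{profile} associated with $\OO$ and $\phi\in\Hu(D_\infty)$ is the sequence of linear solutions $\phi_n=G_n(e^{it\Delta_n}P_n\phi)$. By \eqref{Sconv}, it vanishes along every core orthogonal to $\OO$, and so do its translates by times $h_n^2s$ with $s$ fixed.

\begin{thm}[Linear profile decomposition]\label{T:lin}
Let $(f_n)$ be bounded in $\Hu(D)$. After extraction, there are $J^*\in\{0,1,\dots,\infty\}$, pairwise orthogonal cores $\OO^j$ and nonzero profiles $\phi_n^j$, for $1\le j\le J^*$, with the following properties. For each $j$, either $t_n^j=0$ or $|t_n^j|/(h_n^j)^2\to\infty$. For each finite $J\le J^*$,
\[
e^{it\Delta_D}f_n=\sum_{j\le J}\phi_n^j+w_n^J,
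\]
where $w_n^J$ vanishes along $\OO^1,\dots,\OO^J$, and
\begin{align*}
\nor{\nabla f_n}_2^2&=\sum_{j\le J}\nor{\nabla\phi^j}_2^2+\nor{\nabla w_n^J(0)}_2^2+o(1),\\
\nor{f_n}_6^6&=\sum_{j\le J}\nor{\phi_n^j(0)}_6^6+\nor{w_n^J(0)}_6^6+o(1).
\end{align*}
Finally, $\limsup_n\nor{w_n^J}_S\to0$ as $J\to J^*$.
\end{thm}

\begin{proof}
We follow the scheme of \cite{BG,Ke}. Start from $w_n^0=e^{it\Delta_D}f_n$. Given $w_n^J$, let $\eta_J=\limsup_n\nor{w_n^J}_{L^\infty L^6}$, and stop if $\eta_J=0$. Otherwise choose, along a subsequence, times $t_n$ with $\nor{w_n^J(t_n)}_6\ge\eta_J/2$. The refined Sobolev inequality
\[
\nor f_6\lesssim\nor{\nabla f}_2^{1/3}\nor f_{\dot B^{-1/2}_{\infty,\infty}}^{2/3}
\]
of \cite{GMO} provides $h_n,x_n$ such that $(G_n^{-1}w_n^J)(0)\rightharpoonup\phi\in\Hu(D_\infty)$, with $\nor{\nabla\phi}_2\gtrsim\eta_J^{3/2}$. We normalize the core as in \S\ref{S:cores}, and replace $t_n$ by $0$ if $t_n/h_n^2$ is bounded. By Lemma \ref{L:conv}, this does not change the norm of the weak limit. We call the result $\OO^{J+1}$ and $\phi^{J+1}$, and set $w_n^{J+1}=w_n^J-\phi_n^{J+1}$.

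By construction $w_n^{J+1}$ vanishes along $\OO^{J+1}$. The sequence $w_n^J$ vanishes along the earlier cores but not along $\OO^{J+1}$, so $\OO^{J+1}$ is orthogonal to them. Hence $\phi_n^{J+1}$, and therefore $w_n^{J+1}$, vanish along the earlier cores too.

The expansion of the gradient follows from the weak convergence and the unitarity of the flow. The expansion in $L^6$ follows from the Brezis--Lieb lemma if $t_n=0$. Otherwise it follows from Proposition \ref{P:disp}, which gives $\nor{\phi_n^{J+1}(0)}_6\to0$. Since $\sum_j\nor{\nabla\phi^j}_2^2<\infty$, we have $\eta_J\to0$. We conclude by \eqref{interp} and a diagonal extraction.
\end{proof}

The next result is our substitute for local smoothing. It is the first place where we use the degenerate multiplier.

\begin{prop}[Local compactness]\label{P:loc}
Let $(z_n)$ vanish along $\OO$. If $D=\Omega$ and $\OO$ is compact, suppose that Assumption \ref{A:sym} holds. Then, for every $V\in S$,
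\[
\nor{(G_nV)\nabla z_n}_{L^{5/2}(\R\times\R^3)}\to0 .
\]
\end{prop}

\begin{proof}
The norm is invariant under $G_n$. So we rescale, and regard $z_n$ as a solution in $D_n$ with $z_n(0)\rightharpoonup0$. We have $\nor{V\nabla z_n}_{L^{5/2}}\le\nor V_S\nor{z_n}_X$, so we may assume that $V$ is continuous with compact support. As $\nabla z_n$ is locally bounded in $L^{30/11}_{t,x}$, it is enough to prove that $\nabla z_n\to0$ in $L^2_{\rm loc}(\R\times\R^3)$.

Fix $T$. The nonnegative symmetric matrices
\[
\mu_n=\int_{-T}^T\operatorname{Re}(\nabla z_n\otimes\nabla\bar z_n)\,dt
\]
are bounded in $L^1(\R^3)$. By the Strichartz estimates they are also bounded in $L^{15/11}(\R^3)$. Any weak limit $\mu$ is therefore an \emph{integrable function}, and we must show that $\mu=0$. By Lemma \ref{L:conv}, $z_n\to0$ in $L^2_{\rm loc}$ uniformly on $[-T,T]$. So Lemma \ref{L:mor} with $\iota=0$ gives
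\begin{equation}\label{stress}
\int\mu:\nabla Z\le0
\end{equation}
whenever $Z$ is the limit in $C_c^\infty$ of fields $Z_n$ with $Z_n\cdot\nu\ge0$ on $\partial D_n$ for large $n$. Since $\mu\in L^1$, \eqref{stress} extends to a field $Z$ with bounded gradient if it holds for $\zeta(x/R)Z$ for all large $R$.

\emph{The boundary leaves every compact set.} We take $Z=x$ and get $\int\tr\mu\le0$.

\emph{The limit domain is a half-space.} For large $n$, the part of $\partial D_n$ in $B(0,2R)$ bounds a single convex set. We take $Z_n=\zeta(x/R)(x-a_n)$, where $a_n$ is the point of $\partial D_n$ nearest to the origin. Again $\int\tr\mu\le0$.

\emph{The obstacles shrink to a point $a$.} We take $Z=\big(1-\zeta(\frac{x-a}r)\big)(x-a)$. Its gradient is bounded uniformly in $r$, and $r\to0$ gives $\int\tr\mu\le0$.

\emph{The domain is $D_n=\Omega$.} By \eqref{out} we may take $Z=Mx$. This gives $\int\tr(M\mu M)\le0$. As $\mu\ge0$, it follows that $M\mu=\mu M=0$ almost everywhere. Next let $\varphi=1-\zeta(\cdot/r)$. On the compact set $\partial\Omega\cap\{|Mx|\ge r\}$, the function $Mx\cdot\nu$ has a positive lower bound by \eqref{out}. So for small $\delta>0$ the field
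\[
Z=Mx+\delta\,\varphi(Mx)\,x
\]
satisfies $Z\cdot\nu\ge0$ on $\partial\Omega$. Since $\mu M=0$, we have $\mu:\nabla Z=\delta\varphi(Mx)\tr\mu$ pointwise. The cutoff $\zeta(x/R)$ produces an error $O(\int_{|x|\ge R}|\mu|)$, so \eqref{stress} gives $\int\varphi(Mx)\tr\mu\le0$. Letting $r\to0$, we see that $\mu$ vanishes outside $\Sigma$. This is a null set, so $\mu=0$.
\end{proof}

\section{Construction of a compact flow solution}\label{S:cc}

Let $D$ be $\Omega$ or $\R^3_+$. In this section we make the following hypothesis.
\begin{equation}\label{H}\tag{H}
\text{For every non-compact core, all admissible solutions in $D_\infty$ scatter.}
\end{equation}
For $D=\R^3_+$ this is Theorem \ref{T:euc}. For $D=\Omega$ it will follow once the half-space has been treated.

Let $E_c=E_c(D)$ be the supremum of the $E<E^*$ such that admissible solutions in $D$ of energy at most $E$ have uniformly bounded $S$ norms. By Proposition \ref{P:cauchy} and \eqref{coer}, $E_c>0$.

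Let $f_n\in\Hu(D)$ be admissible with $\En(f_n)\to E<E^*$, and apply Theorem \ref{T:lin}. Set $E_j=\En(\phi^j)$ if $t_n^j=0$, and $E_j=\frac12\nor{\nabla\phi^j}_2^2$ otherwise. Then
\begin{equation}\label{dec}
E=\sum_{j\le J}E_j+\lim_n\En(w_n^J(0)).
\end{equation}
In the focusing case, the squared gradient norm of each piece is at most $3E+o(1)$, and $3E<\Gamma$. So \eqref{coer} applies to each piece for both signs. All terms of \eqref{dec} are thus nonnegative, and $E_j>0$.

\begin{prop}\label{P:nl}
Let $u_n$ be the solution with datum $f_n$. In each of the following situations, $u_n$ exists on $I_n$ for large $n$, and $\limsup_n\nor{u_n}_{S(I_n)}<\infty$.
\begin{enumerate}
\item[(a)] $I_n=\R$, $E_j<E_c$ for every compact core $\OO^j$, and Assumption \ref{A:sym} holds if $D=\Omega$.
\item[(b)] $D=\Omega$ and $I_n=[0,\delta_n]$ with $\delta_n\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
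We treat (a) first.

\emph{Step 1: nonlinear profiles.} Let $\sigma_n^j=-t_n^j/(h_n^j)^2\to\sigma^j\in\{0,\pm\infty\}$. Let $U^j$ solve \eqref{prof} in $D^j_\infty$ with $\phi=\phi^j$ and $\sigma=\sigma^j$. It is admissible and has energy $E_j$. By \eqref{H}, or because $E_j<E_c$, it is global and belongs to $X$. For small $E_j$ we have $\nor{F(U^j)}_Y\lesssim E_j^{5/2}$. Hence
\begin{equation}\label{sum}
\sum_j\nor{F(U^j)}_Y<\infty .
\end{equation}
Omitting the index $j$ on $\Delta_n$ and $P_n$, define
\[
V_n^j(t)=e^{it\Delta_n}P_n\phi^j-i\iota\int_{\sigma_n^j}^te^{i(t-s)\Delta_n}P_nF(U^j(s))\,ds,\qquad v_n^j=G_n^jV_n^j .
\]
Then $v_n^j(0)=\phi_n^j(0)$, and $V_n^j$ is bounded in $X$. Apply \eqref{Sconv} to $\phi^j$ and to $F(U^j(s))$ for almost every $s$. Minkowski's inequality and dominated convergence show that $V_n^j\to U^j$ in $S(\R)$, and in $X(I)$ for bounded $I$. It follows that
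\begin{equation}\label{err}
\nor{F(V_n^j)-P_nF(U^j)}_Y\to0 .
\end{equation}
Indeed, on $|t|\le T$ we use \eqref{lip} and $P_nF(U^j)\to F(U^j)$. On $|t|\ge T$, the upper limit of each term is $O(\nor{U^j}^4_{S(|t|\ge T)})$.

\emph{Step 2: interactions.} For $j,k\le J$ with $k\ne j$, we claim that
\begin{equation}\label{inter}
\nor{v_n^j\nabla v_n^k}_{L^{5/2}_{t,x}}+\nor{v_n^j\nabla w_n^J}_{L^{5/2}_{t,x}}\to0 .
\end{equation}
By Step 1 we may replace $v_n^j$ by $G_n^jU^j$. The second term then tends to zero by Proposition \ref{P:loc}. For the first term, we have
\[
|\nabla v_n^k|\le|\nabla\phi_n^k|+\int_\R|\nabla z_{n,s}|\,ds,\qquad z_{n,s}=G_n^k\big(e^{i(\cdot-s)\Delta_n}P_nF(U^k(s))\big).
\]
The linear solutions $\phi_n^k$ and $z_{n,s}$ vanish along $\OO^j$, and $\nor{z_{n,s}}_X\lesssim\nor{\nabla F(U^k(s))}_2$. So Proposition \ref{P:loc} and dominated convergence give \eqref{inter}.

\emph{Step 3: the approximate solution.} Let $v=\sum_{j\le J}v_n^j$, $w=w_n^J$ and $\tilde u=v+w$. Then $\tilde u(0)=f_n$. By \eqref{duh} and \eqref{sum}, there is $A$ independent of $J$ such that $\nor{\tilde u}_X+\nor v_X+\nor w_X\le A$ for large $n$. By \eqref{err},
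\[
\iota(i\partial_t+\Delta)\tilde u-F(\tilde u)=\Big(\sum_{j\le J}F(v_n^j)-F(v)\Big)+\big(F(v)-F(v+w)\big)+o_Y(1).
\]
The gradient of the first bracket is bounded by
\[
C_J\sum_{j\ne k}|v_n^j||\nabla v_n^k|\sum_l|v_n^l|^3 ,
\]
and the gradient of the second by
\[
C|w|(|v|+|w|)^3|\nabla v|+C|w|^4|\nabla w|+C|v|^4|\nabla w| .
\]
H\"older's inequality and \eqref{inter} show that the upper limit of the $Y$ norm of the error is at most $C(A)\limsup_n\nor{w_n^J}_S$. For $J$ large, Proposition \ref{P:cauchy}(4) applies and proves (a).

In situation (b), we keep these definitions for the non-compact cores, and take $v_n^j=\phi_n^j$ for the compact ones. For the latter, $h_n^j=1$ and $|I_n|\to0$, so $\nor{v_n^j}_{S(I_n)}\to0$. Thus $\nor{F(v_n^j)}_{Y(I_n)}\to0$, and \eqref{inter} holds on $I_n$ without using Proposition \ref{P:loc} for a compact core. Step 3 is unchanged.
\end{proof}

By the \emph{symmetries} of $\R^3_+$ we mean dilations and horizontal translations. For $\Omega$, the only symmetry is the identity.

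\begin{thm}[Compact flow solution]\label{T:crit}
Suppose \eqref{H}, and Assumption \ref{A:sym} if $D=\Omega$. If $E_c<E^*$, there is an admissible maximal solution of energy $E_c$ whose orbit is relatively compact in $\Hu(D)$ modulo the symmetries of $D$.
\end{thm}

\begin{proof}
Let $u_n$ be admissible solutions with $\En(u_n)\to E_c$, whose $S$ norms on the positive and on the negative parts of their lifespans both tend to infinity. Such solutions exist, by the definition of $E_c$ and a translation in time. We claim that for any such sequence, $f_n=u_n(0)$ has a convergent subsequence modulo symmetries.

By Proposition \ref{P:nl}(a), some compact core has $E_j\ge E_c$. By \eqref{dec} and \eqref{coer}, it is the only core, and $w_n^1(0)\to0$ in $\Hu(D)$. Suppose that $|t_n^1|/(h_n^1)^2\to\infty$. Then the $S$ norm of $e^{it\Delta_D}f_n$ tends to zero on one of the half-lines $\pm t\ge0$, and Proposition \ref{P:cauchy}(2) contradicts the choice of $u_n$. So $t_n^1=0$, which proves the claim.

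The limit is admissible and has energy $E_c$. By Proposition \ref{P:cauchy}(4), the corresponding solution $u$ has infinite $S$ norm in both time directions. The claim applied to $u(t_n+\cdot)$, for an arbitrary sequence $(t_n)$ in the lifespan, gives the compactness.
\end{proof}

\section{Rigidity}\label{S:rig}

\begin{thm}[Rigidity]\label{T:rig}
Let $D=\R^3_+$, or let $D=\Omega$ satisfy Assumption \ref{A:sym}. No admissible maximal solution of positive energy has an orbit that is relatively compact modulo the symmetries of $D$.
\end{thm}

\begin{proof}
Let $u$ be such a solution. No limit point of its normalized orbit is zero, so $\inf_t\nor{u(t)}_6>0$.

\emph{The case $D=\Omega$.} By compactness, $u$ is global. By \eqref{out}, we may apply Lemma \ref{L:mor} with $Z=\zeta(x/R)Mx$. By Lemma \ref{L:var}, the spatial integral on the right-hand side is at least
\[
2c_0-C\int_{|x|\ge R}\Big(|\nabla u|^2+|u|^6+\frac{|u|^2}{|x|^2}\Big),
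\]
where $c_0>0$ and $C$ do not depend on $R$ or $t$. By compactness and Hardy's inequality, this is at least $c_0$ for all $t$ once $R$ is large. The left-hand side is $O(R^2)$. So $c_0T\lesssim R^2$ for every $T$, which is absurd.

\emph{The case $D=\R^3_+$.} Let $\ell(t)$ be a median of $x_3$ for the measure $|u(t)|^6dx$. Modulo horizontal translations, the functions $\ell(t)^{1/2}u(t,\ell(t)\,\cdot)$ lie in a compact subset of $\Hu(D)\setminus\{0\}$. We will use Hardy's inequality $\nor{f/x_3}_2\le2\nor{\partial_3f}_2$. It also justifies the use of cutoffs and multipliers that depend on $x_3$ only.

Let $m_R(t)=\nor{\zeta(x_3/R)u(t)}_2$. Local conservation of mass gives $|m_R(t)-m_R(t')|\le C|t-t'|/R$. By compactness, there are $c,A_0>0$ and a function $\eta$ with $\eta(0^+)=0$ such that
\[
m_R(t)\ge c\,\ell(t)\quad\text{if }R\ge A_0\ell(t),\qquad m_R(t)\le R\,\eta(\ell(t)/R).
\]
We deduce that for each $T$ there is $c(T)>0$ such that, within the lifespan,
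\begin{equation}\label{slow}
|t-t'|\le T\ell(t)^2\quad\Longrightarrow\quad\ell(t')\ge c(T)\ell(t).
\end{equation}
Indeed, rescale so that $\ell(t)=1$, and take $R\ge A_0$ with $CT/R\le c/2$. Then $R\,\eta(\ell(t')/R)\ge c/2$. The solution can be continued from any time $t$ for a duration $\gtrsim\ell(t)^2$, so \eqref{slow} shows that $u$ is global.

Now apply Lemmas \ref{L:mor} and \ref{L:var} with $Z=\zeta(x_3/R)x_3e_3$. As in the first case, there is $A_1$ such that any interval on which $\ell\le R/A_1$ has length $O(R^2)$. Take $R=2A_1\ell(t)$. We obtain $T_0$ such that, for every $t$, some $t'\in[t,t+T_0\ell(t)^2]$ satisfies $\ell(t')\ge2\ell(t)$. Iterating from $t_0=0$ gives times $t_k$ with
\[
\ell(t_k)\ge2^k\ell(0),\qquad0\le t_k\le T_0\sum_{j<k}\ell(t_j)^2\le T_0\ell(t_k)^2 .
\]
This contradicts \eqref{slow} with $t=t_k$ and $t'=0$, for $k$ large.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:gwp}]
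Theorems \ref{T:euc}, \ref{T:crit} and \ref{T:rig} give $E_c(\R^3_+)=E^*$. So admissible solutions scatter in every half-space, and \eqref{H} holds for $D=\Omega$.

Under Assumption \ref{A:sym}, Theorems \ref{T:crit} and \ref{T:rig} now give $E_c(\Omega)=E^*$. This is the $L^5L^{30}$ bound of Theorem \ref{T:main}. It implies scattering, and the $L^{10}$ bound follows by interpolation with $L^\infty L^6$.

Without Assumption \ref{A:sym}, fix $E<E^*$. There are $\delta,C>0$ such that every admissible solution of energy at most $E$ exists on $[0,\delta]$ and has $\nor u_{S([0,\delta])}\le C$. Otherwise a sequence of counterexamples, with $\delta_n\to0$ and $C_n\to\infty$, would contradict Proposition \ref{P:nl}(b). Theorem \ref{T:gwp} follows by conservation of energy and time reversal.
\end{proof}

\section{Geometric facts}\label{S:geo}

A ray reflected by a convex obstacle cannot return to it before being reflected by another one. So the successive reflections of a ray at positive times define a word $J=(j_1,\dots,j_k)$ with $j_{l+1}\ne j_l$. Tangential contacts are not recorded.

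\subsection{Lengths of rays}

\begin{lem}\label{L:len}
For $x_0\in\overline\Omega$ and $y_0\in\R^3$, there is a locally finite set $\mathcal L\subset[0,\infty)$ such that
\[
|\gamma_\tau(x_0,\omega)-y_0|\ge\dist(\tau,\mathcal L)\qquad\text{for all }\tau\ge0,\ \omega\in\mathbb S^2 .
\]
\end{lem}

\begin{proof}
For a word $J$ and $q\in\Theta_{j_1}\times\dots\times\Theta_{j_k}$, let
\[
\Lambda_y(q)=|q_1-x_0|+|q_2-q_1|+\dots+|y-q_k|,\qquad L_J(y)=\min_q\Lambda_y(q).
\]
Consider a ray from $x_0$ to $y$, with word $J$ and reflection points $p_1,\dots,p_k$ strictly between its endpoints in time. The law of reflection says that $\nabla_{q_l}\Lambda_y(p)=-c_l\nu(p_l)$ with $c_l>0$. Since $\Lambda_y$ is convex,
\begin{equation}\label{min}
\Lambda_y(q)\ge\Lambda_y(p)+\sum_lc_l\,\nu(p_l)\cdot(p_l-q_l).
\end{equation}
By strict convexity of the obstacles, the sum is positive unless $q=p$. So the ray has length $L_J(y)$.

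Each $L_J$ is $1$-Lipschitz, and $L_J\ge(k-1)d$ when $k\ge2$. Hence $\mathcal L=\{L_J(y_0)\}_J$, where the empty word is included, has the required properties.
\end{proof}

\subsection{Weak trapping}
For two obstacles, a stronger form of the next lemma is \cite[Lemma 8.2]{LL}.

\begin{lem}\label{L:esc}
For every $x_0\in\overline\Omega$ and almost every $\omega$, we have $|\gamma_\tau(x_0,\omega)|\to\infty$ as $\tau\to+\infty$.
\end{lem}

\begin{proof}
It suffices to show that almost every ray has finitely many reflections. This is clear for $N=1$, so let $N\ge2$. If $x_0\in\partial\Omega$, by mirror symmetry we only need to consider outgoing directions.

Let $I_J$ be the set of directions whose first $k$ reflections form the word $J$. By \eqref{min}, the map $\omega\mapsto p_k\in\partial\Theta_{j_k}$ is injective on $I_J$. Near each point of $I_J$ it is the restriction of a smooth map, obtained by reflecting on the prescribed obstacles and ignoring the others. We bound its Jacobian from below with the classical laws of geometrical optics, see \cite{Ik}.

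The wave front issued from $x_0$ has a nonnegative second fundamental form $B$. A free flight of length $t$ multiplies its area element by $\det(I+tB)$. A reflection preserves the area element, and adds to $B$ a positive form whose determinant is four times the Gauss curvature of the obstacle. So each flight between two obstacles multiplies the area element by at least $1+4\kappa^2d^2$. The first flight has length bounded below in terms of $x_0$.

Therefore $|I_J|\le C(x_0)(1+4\kappa^2d^2)^{-k}$. There are $N(N-1)^{k-1}$ words of length $k$, and $N-1<1+4\kappa^2d^2$ by Assumption \ref{A:ik}. So the measure of the set of directions with at least $k$ reflections tends to zero.
\end{proof}

\appendix
\section{The Riesz transform}

The following bound is proved in \cite{KVZ2} outside one convex obstacle, and in \cite{JL} for general exterior domains. We include a short proof in the range that we need.

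\begin{lem}\label{L:riesz}
For $3/2<r<3$, we have $\nor{\nabla H^{-1/2}g}_r\lesssim\nor g_r$.
\end{lem}

\begin{proof}
Let $B(0,R/2)$ contain the obstacles. Set $\chi=\zeta(\cdot/R)$ and $B=\Omega\cap B(0,3R)$. Let $v(s)=e^{-sH}g$ and $b(s)=[\Delta,\chi]v(s)$, and normalize $\nor g_r=1$. The Duhamel formula for $\chi v$ and for $(1-\chi)v$ gives
\[
v(t)=e^{t\Delta_B}\chi g+e^{t\Delta}(1-\chi)g+\int_0^t\big(e^{(t-s)\Delta}-e^{(t-s)\Delta_B}\big)b(s)\,ds .
\]
We insert this in $H^{-1/2}g=\pi^{-1/2}\int_0^\infty t^{-1/2}v(t)\,dt$. The first two terms give the Riesz transforms of the smooth bounded domain $B$ and of $\R^3$. Both are bounded on $L^r$, see \cite{Se} for the first.

Domination by the free heat kernel and analyticity of the semigroup give, for $m=0,1$,
\[
\nor{H^mv(s)}_r\lesssim s^{-m},\qquad\nor{H^mv(s)}_\infty\lesssim s^{-m-3/2r}.
\]
By interior elliptic estimates, $\nor{b(s)}_r\lesssim\min(s^{-1/2},s^{-3/2r})$. Since $b$ is supported in a fixed compact set,
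\[
\nor{\nabla(e^{\tau\Delta}-e^{\tau\Delta_B})b}_r\lesssim\min(\tau^{-1/2},\tau^{-2+3/2r})\nor b_r .
\]
So the third term contributes at most a constant times
\[
\int_0^\infty\!\!\int_0^\infty(s+\tau)^{-1/2}\min(\tau^{-1/2},\tau^{-2+3/2r})\min(s^{-1/2},s^{-3/2r})\,ds\,d\tau,
\]
which is finite for $3/2<r<3$.
\end{proof}

\end{document}
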